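\documentclass[reqno]{amsart}
\usepackage[scale=0.75,centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{OQ}{Open Question}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Ow}{\mathcal O^{\omega}}
\newcommand{\DD}{\mathcal D}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\mathbf x}
\newcommand{\tid}{\theta^{\rm id}}
\newcommand{\tf}{\theta^{\flat}}
\newcommand{\tnu}{\tilde\nu}
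\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}

\title{Anomalous dissipation from rest with $C^{1,\alpha}$ forces in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove anomalous dissipation for the forced $4d$ incompressible Navier--Stokes equations with zero initial datum and body forces that converge in $C^0_tC^{1,\alpha}_x$, for a small $\alpha>0$. In this class the Euler equations are classically well posed. Earlier examples use forces that are not uniformly Lipschitz and that prescribe the mixing flow. Here the cascade is driven by the component of the velocity which carries the energy, and it passes through a singularity of the forced Euler equations. The dissipation $\nu|\nabla v_\nu|^2$ is bounded pointwise, so the anomalous dissipation measure is non-zero and absolutely continuous in space and time. The proof combines an exact mixing step, built from the dispersionless Toda system, with a small vibrating shear that acts as gravity.
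\end{abstract}

\maketitle

\section{Introduction}

This paper concerns a fluid on $\T^4=\R^4/\Z^4$ which starts from rest and is driven by a body force:
\begin{equation}\label{NS}\tag{NS}
\begin{cases}
\p_t v_\nu+v_\nu\cdot\nabla v_\nu+\nabla p_\nu=\nu\Delta v_\nu+F_\nu,\\
\diver v_\nu=0,\qquad v_\nu(0,\cdot)=0.
\end{cases}
\end{equation}
For $\nu=0$ these are the forced Euler equations. The zeroth law of turbulence \cite{K41} predicts \emph{anomalous dissipation}, that is,
\begin{equation}\label{AD}
\limsup_{\nu\downarrow0}\ \nu\int_0^T\!\!\int_{\T^4}|\nabla v_\nu|^2>0,
\end{equation}
even when the data and the forces contain no small scales. Those scales should be created by the nonlinearity. An example of \eqref{AD} is therefore closer to the physical prediction the more regular its forces are. We use the following terminology, which specializes that of \cite{JS23} to smooth solutions.

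\begin{definition}
Let $v_{\nu_j}$ be smooth solutions of \eqref{NS} with $\nu_j\to0$ and $F_{\nu_j}\to F_0$ in $L^1_tL^2_x$. A weak limit $v_0$ of $v_{\nu_j}$ which solves the Euler equations with force $F_0$ is a \emph{weak physical solution}. A weak* limit point of $\nu_j|\nabla v_{\nu_j}|^2$ is an \emph{anomalous dissipation measure}.
\end{definition}

Bru\`e and De Lellis \cite{BDL} gave the first example of \eqref{AD} with a fixed smooth datum. It is three-dimensional, and its forces are bounded in $C^0_tC^\beta_x$ for every $\beta<1$. Later examples reach the Onsager-critical regularity of the velocity \cite{BCCDLS,CP}, have prescribed dissipation behaviour \cite{Ch}, or use other geometries \cite{Li}. Johansson and Sorella \cite{JS23} obtained, in dimension four, time-independent $C^\beta$ forces and a dissipation measure whose time marginal has a non-trivial absolutely continuous part; see also \cite{JS24}.

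These constructions share one scheme. Some components of the velocity form a prescribed mixing flow, the force is whatever that flow requires, and the remaining component is a passive scalar as in \cite{DEIJ}. In particular the forces are not uniformly Lipschitz. For $(2+\frac12)$-dimensional flows this cannot be avoided: Lipschitz forces keep the planar vorticity bounded, and the DiPerna--Lions theory then rules out \eqref{AD}. More generally, as explained in \cite[Section 1]{BDL}, an example with smooth data and forces bounded in $C^{1,\alpha}$ must contain a finite-time singularity of the Euler equations in a class where they are well posed. Such singularities are now known \cite{El,CM,AB,OAI,ABC}. However, a singularity need not transfer a fixed amount of energy to small scales, and those works do not give \eqref{AD}. To our knowledge, no example of \eqref{AD} on a torus with smooth data and uniformly Lipschitz forces has appeared in any dimension. Our result provides one.

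\begin{maintheorem}\label{thmA}
Let $\alpha=10^{-3}$. There exist viscosities $\nu_j\downarrow0$, forces $F_{\nu_j}\in C^\infty([0,2]\times\T^4;\R^4)$ and a force $F_0$ with
\begin{equation}\label{conv}
F_{\nu_j}\to F_0\qquad\text{in }C\big([0,2];C^{1,\alpha}(\T^4;\R^4)\big),
\end{equation}
such that \eqref{NS} has a smooth solution $v_{\nu_j}$ on $[0,2]$ with $\sup_j\|v_{\nu_j}\|_{L^\infty}<\infty$, and, for some constants $0<c<C$,
\begin{equation}\label{diss}
\nu_j|\nabla v_{\nu_j}|^2\le C\ \text{ on }[0,2]\times\T^4,\qquad
\nu_j\int_{\T^4}|\nabla v_{\nu_j}(t,\cdot)|^2\ge c\ \text{ for all }t\in[1,2].
\end{equation}
In particular \eqref{AD} holds, and every anomalous dissipation measure is non-zero and has a bounded density with respect to $\mathcal L^1\otimes\mathcal L^4$.

Furthermore, $v_{\nu_j}$ converges weakly* in $L^\infty$ to a weak physical solution $v_0$. This solution is smooth on $[0,1)\times\T^4$, its gradient is unbounded as $t\uparrow1$, and $F_0=0$ for $t\ge1$.
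\end{maintheorem}

\begin{remark}
We comment on the scope of the theorem.
\begin{itemize}
\item Adding dummy variables gives the same statement on $\T^d$ for every $d\ge4$. The proof does not cover $d=3$.
\item The exponent $\alpha$ is not optimized, but the argument does not reach smooth forces. As in \cite{BDL,JS23}, the forces depend on the viscosity and the viscosities form a sequence.
\item For $t\ge1$ the convergence to $v_0$ is only weak and $v_0$ is stationary. The dissipation measure is thus not the Duchon--Robert distribution of $v_0$, and we do not settle \cite[Open Question 1]{JS23}.
\end{itemize}
\end{remark}

\begin{OQ}
Does Theorem \ref{thmA} hold on $\T^3$, with forces converging in $C^\infty$, or with a force independent of the viscosity?
\end{OQ}

We now describe the mechanism. Write $\T^4=\T^2_\bx\times\T^2_z$. The velocity is close to $(u,\theta e)$, where $e\in\R^2$ is a fixed vector, $\theta$ has size one and $u$ is small. A large-scale shear in the $\bx$-directions, depending on $z$, acts on $\theta$ as gravity acts on a density. A very weak gravity suffices to move $\theta$ across thin layers, and this is why the force can be regular. When the gravity also vibrates, the averaged effect of the vibration cancels the inertia of the fluid, so that $u$ obeys Darcy's law. For long thin fingers Darcy's law reduces to the dispersionless Toda system. From it we obtain a flow which turns horizontal layers of $\theta$ into much thinner vertical ones. Iterating this step brings a fixed amount of energy to the viscous scale by time $1$.

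On a torus the gravity must have zero mean in $z$. We choose $e$ irrational, so that the gravity can vary very slowly along $e$ and different values of $z$ can be treated in turn. This is where the fourth dimension is used.

Several ingredients come from earlier work. The amplification of a finer layer by a coarser one is the principle of \cite{CM,CLM} and of the blow-up constructions that followed. The dispersionless Toda system as a sorting flow on the annulus is due to Bloch, Flaschka and Ratiu \cite{BFR}, and its relation to porous media is studied in \cite{KM}. The averaged force produced by a vibrating gravity is classical in thermal convection \cite{GL}. The iteration of an exact mixing step follows \cite{ACM,BDL}.

\subsection*{Plan of the paper}
Section \ref{sec:not} fixes the notation. In Section \ref{sec:block} we choose the parameters and construct the building block, and in Section \ref{sec:planar} we assemble the blocks into a planar cascade. Section \ref{sec:lift} turns planar flows into solutions on $\T^4$ with small forces. Theorem \ref{thmA} is proved in Section \ref{sec:proof}.

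\section{Notation}\label{sec:not}

We write points of $\T^4$ as $(\bx,z)$ with $\bx=(x_1,x_2)\in\T^2$ and $z\in\T^2$. Unless they carry a subscript or are applied to $v$, the operators $\nabla$, $\diver$, $\curl$, $\Delta$ and the Leray projector $\PP$ act in $\bx$. The mean in $\bx$ is $\langle f\rangle$. Functions depend on $z$ only through a phase $\varphi=k\cdot z\in\T$, with $k\in\Z^2$.

The construction proceeds in stages $q\ge q_0$, with the frequencies $\lambda_q$ and $\omega_q$ of Subsection \ref{sec:par}. In stage $q$ we set $(x,y)=(x_1,x_2)$ if $q$ is even and $(x,y)=(x_2,x_1)$ if $q$ is odd. We write $u=u^{(x)}e_x+u^{(y)}e_y$ and $\curl u=\p_xu^{(y)}-\p_yu^{(x)}$.

The letter $K$ denotes any quantity which is $\lambda_q^{o(1)}$ as $q\to\infty$. It may depend on the number of derivatives being estimated, and it is uniform in all other parameters. Examples are $\exp(q^C)$ and $(\log\lambda_q)^C$. Since $\log\lambda_q$ grows geometrically, a product $K_{q_0}\cdots K_q$ of such quantities is again one.

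In stage $q$ we write $f=\OO(A)$ if, for all $i,l,m\ge0$,
\[
|\p_x^i\p_y^l\p_*^mf|\le KA\,\lambda_{q+1}^i\lambda_q^l .
\]
Here $\p_*$ stands for derivatives in $t$, in $\varphi$, or in the parameter $\varsigma$ of Subsection \ref{sec:reg}. We write $f=\Ow(A)$ if each $\p_t$ is allowed to cost an additional factor $\omega_q$. We use the following facts without further comment.
\begin{itemize}
\item Both classes are preserved by $\nabla\Delta^{-1}$ and by $\nabla^2\Delta^{-1}$. The latter loses only a factor $\log\lambda_q$.
\item They are preserved by $u\cdot\nabla$ if $u^{(x)}=\OO(\lambda_{q+1}^{-1})$ and $u^{(y)}=\OO(\lambda_q^{-1})$. They are also preserved by composition with an area-preserving map whose displacement obeys these two bounds, and by composition with its inverse.
\item A function of $(\bx,\varphi)$ which is $\OO(A)$ in stage $q$ is $\OO(A)$ in stage $q+1$.
\end{itemize}

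\section{Construction of the building block}\label{sec:block}

\subsection{Choice of parameters}\label{sec:par}
We set
\[
\lambda_q=2^{(1.002)^q},\quad a_q=\frac{\lambda_{q+1}}{\lambda_q}=\lambda_q^{1/500},\quad
\omega_q=a_q^4,\quad \delta_q=\frac{\lambda_{q-1}}{\lambda_{q+1}},\quad \eta_q=q^{-16},\quad t_q=1-\frac1q,
\]
and take $q_0$ large. Within a fixed stage we drop the index $q$ from $a,\omega,\delta,\eta$, and we write $N=\lambda_{q+1}=a^{501}$.

With $n_j=2^{50^j}$, define
\[
e=\Big(1,\sum_{i\ge1}n_i^{-1}\Big),\qquad k_j=\Big(-n_j\sum_{i\le j}n_i^{-1},\,n_j\Big)\in\Z^2,\qquad
\eps_j=k_j\cdot e\in[n_j^{-49},2n_j^{-49}].
\]
Let $j(q)$ be the largest $j$ with $\eps_j^{-1}\le\lambda_q^{0.94}$. In stage $q$ we use $k=k_{j(q)}$ and $\eps=\eps_{j(q)}$. Since $|k_j|\le2(2/\eps_j)^{1/49}$ and $\eps_{j+1}^{-1}\le(2/\eps_j)^{50}$, we have
\begin{equation}\label{dio}
\eps\le a^{-9},\qquad |k|\le a^{10},\qquad \eps|k|\le a^{-8},\qquad |k|/\eps\le a^{-20}\lambda_q .
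\end{equation}

\subsection{A solution of the dispersionless Toda system}
We consider
\begin{equation}\label{toda}
\p_\tau b=R\,\p_YR,\qquad \p_\tau R=R\,\p_Yb .
\end{equation}
Let $s\in\mathbb S=\R/2\pi\Z$. A direct computation shows that \eqref{toda} holds if and only if $b+R\cos s$ is transported by the divergence-free field
\begin{equation}\label{todafield}
(\dot Y,\dot s)=(-R\cos s,\ \p_YR\,\sin s).
\end{equation}

\begin{lemma}\label{lem:toda}
Let $\eta>0$ be small. There are compact intervals $I^\circ\subset I\subset(0,1)$ with $|I^\circ|\ge1-C\eta^{1/2}$ and $\operatorname{dist}(I^\circ,\p I)\ge\eta^{2}$, a smooth function $\Theta\colon I\to[-1+\frac\eta2,1-\frac\eta2]$ and a smooth solution $(b,R)$ of \eqref{toda} on $(-\infty,\eta]\times I$ with the following properties.
\begin{enumerate}
\item[(T1)] $R\ge0$ is supported in a fixed compact subset of the interior of $I^\circ$, and $2\eta\le\Theta'\le C\eta^{-1/2}$.
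\item[(T2)] For $\tau=0$ and $Y\in[\eta^{1/4},1-\eta^{1/4}]$ we have $b+R=1-\eta Y^{-2}$ and $b-R=-1+\eta(1-Y)^{-2}$.
\item[(T3)] $\|R(\tau)\|_{C^m}+\|b(\tau)-\Theta\|_{C^m}\le\exp(\eta^{-C_m})e^{\eta\tau}$ for every $m$, and $\int_{-\infty}^\eta\|R\|_{C^2}\,d\tau\le\eta^{-C}$.
\item[(T4)] The density $\varrho=(\Theta^{-1})'$ satisfies $\pi\sqrt{1-\theta^2}\,\varrho(\theta)\le1+C\eta^{1/8}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1: The datum at $\tau=0$.} Put $f_+=1-\eta Y^{-2}$, $f_-=-1+\eta(1-Y)^{-2}$, and
\[
I=\{f_+-f_-\ge-\eta/2\},\qquad I^\circ=\{f_+-f_-\ge-\eta/4\}.
\]
Fix a smooth convex function $\kappa$ with $\kappa(t)=\max(t,0)$ for $|t|\ge1/8$, and set $2R=\eta\,\kappa((f_+-f_-)/\eta)$. Define $b$, and $\rho_\pm=b\pm R$, by $\rho_+=f_+$ for $Y\le\frac12$ and $\rho_-=f_-$ for $Y\ge\frac12$.

Then (T2) holds, $\rho_+\ge f_+$, $\rho_-\le f_-$ and $|\rho_\pm|\le1-\eta/2$. All derivatives of $\rho_\pm$ are bounded by powers of $1/\eta$. Each $\p_Y\rho_\pm$ is a convex combination of $f_+'$ and $f_-'$, so
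\begin{equation}\label{slopes}
2\eta\le\p_Y\rho_\pm\le C\eta^{-1/2}.
\end{equation}

\textbf{Step 2: Existence.} The system \eqref{toda} is symmetric hyperbolic and preserves the set $\{R>0\}$. With $D_\pm=-\p_\tau\pm R\p_Y$ it reads $D_\pm\rho_\pm=0$. The functions $h_\pm=1/\p_Y\rho_\pm$ satisfy
\begin{equation}\label{heq}
D_\pm h_\pm=\frac{h_\mp-h_\pm}{2h_\mp}.
\end{equation}
By the maximum principle, \eqref{slopes} persists for $\tau\le0$. Hence the solution exists for all $\tau\le0$, and $R\le e^{2\eta\tau}$. The interval $[0,\eta]$ is much shorter than the inverse of the initial Lipschitz norm. There the local theory gives existence and polynomial bounds in $1/\eta$, so from now on $\tau\le0$.

\textbf{Step 3: Decay of $\p_YR$.} On $\{R>0\}$ the functions $\rho_\pm$ are local coordinates, with coordinate fields $\p_\mp=\pm\frac{h_\mp}{2R}D_\pm$. In these coordinates \eqref{heq} becomes
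\[
\p_-h_+=\p_+h_-=\frac{h_--h_+}{2(\rho_+-\rho_-)},
\]
and this linear system commutes with $\p_++\p_-$. Let $d=h_+-h_-=-2h_+h_-\p_YR$. It follows that
\[
M_\pm=(\p_++\p_-)h_\pm=h_\pm\p_Yh_\pm\pm\frac{d^2}{4Rh_\mp}
\qquad\text{solve}\qquad D_\pm M_\pm=\frac{M_\mp-M_\pm}{2h_\mp}.
\]
Since $R\ge0$, we have $(\p_YR)^2\le2R\|\p_Y^2R\|_\infty$. Thus $M_\pm$ are bounded on compact time intervals, and bounded by $\eta^{-C}$ at $\tau=0$. The maximum principle gives $|M_\pm|\le\eta^{-C}$ for all $\tau\le0$.

Now $\p_Y(h_++h_-)=M_+/h_++M_-/h_-$, because the singular terms cancel. So \eqref{heq} yields
\[
-\p_\tau\frac{d}{\sqrt R}=-\frac{\p_Yb}{2}\,\frac d{\sqrt R}-\sqrt R\,\Big(\frac{M_+}{h_+}+\frac{M_-}{h_-}\Big).
\]
As $\p_Yb>0$ and $\sqrt R\le e^{\eta\tau}$, we get $d^2\le\eta^{-C}R$. Together with the bound on $M_\pm$, this gives
\begin{equation}\label{RY}
|\p_YR|\le\eta^{-C}e^{\eta\tau},\qquad |\p_Y^2R|\le\eta^{-C}.
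\end{equation}

\textbf{Step 4: Higher derivatives.} Let $E=\|\p_Y^mb\|_2^2+\|\p_Y^mR\|_2^2$ with $m\ge3$. We compute $-\dot E$. The term $-2\int\p_Yb\,|\p_Y^mR|^2$ is non-positive. The terms with $m+1$ derivatives combine, after an integration by parts, into one bounded by $\|\p_YR\|_\infty E$. The other terms coming from $R\p_YR$ obey the same bound, up to a constant. For $1\le i\le m-1$ and $\sigma=\frac{i-1}{m-1}<1$, the Gagliardo--Nirenberg inequality gives
\[
\|\p_Y^iR\ \p_Y^{m+1-i}b\|_2\le C_m\|\p_YR\|_\infty^{1-\sigma}\|\p_Yb\|_\infty^{\sigma}\big(E^{1/2}+\eta^{-C}\big).
\]
By \eqref{RY}, $-\dot E\le\eta^{-C_m}e^{\eta\tau/m}(E+1)$, so $E\le\exp(\eta^{-C_m})$.

Interpolating with $R\le e^{2\eta\tau}$ gives the first bound in (T3) for $R$. The equation for $b$ then gives a limit $\Theta=b(-\infty)$ with the same rate, and (T1) follows from \eqref{slopes}. Finally $\|R\|_{C^2}\le\min\{\eta^{-C},\exp(\eta^{-C})e^{\eta\tau}\}$, whose integral is at most $\eta^{-C}$.

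\textbf{Step 5: Proof of (T4).} The flow of \eqref{todafield} preserves area. Hence $\varrho$ is the density of the law of $\rho_+\cos^2\frac s2+\rho_-\sin^2\frac s2$ at $\tau=0$, under $dY\,ds/2\pi$. A value $Y$ with $R>0$ contributes $\frac1\pi[(\rho_+-\theta)(\theta-\rho_-)]^{-1/2}$ for $\theta\in(\rho_-,\rho_+)$. By symmetry we may assume $\theta\ge0$. We split $I$ into three zones.

On $\{Y\le1-\eta^{1/4}\}$ we have $\rho_+=f_+$ and $\theta-\rho_-\ge(1-\eta^{1/2})(1+\theta)$. Moreover
\[
\int_0^1(f_+-\theta)_+^{-1/2}\,dY=\frac{\sqrt{(1-\theta-\eta)_+}}{1-\theta}\le\frac1{\sqrt{1-\theta}},
\]
where the integrand is zero when $f_+\le\theta$. This zone therefore contributes at most $(1+\eta^{1/2})/(\pi\sqrt{1-\theta^2})$.

The second zone, $\{1-\eta^{1/4}\le Y\le1-\sqrt{2\eta}\}$, has $\rho_-\le-\frac12$. The third zone, $\{Y\ge1-\sqrt{2\eta}\}$, has $\p_Y\rho_-\ge(2\eta)^{-1/2}$. On both, $\rho_+\ge1-2\eta$.

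If $1-\theta\ge4\eta$, then $\rho_+-\theta\ge(1-\theta)/2$ there, and the two zones contribute at most $C\eta^{1/4}(1-\theta)^{-1/2}$. If $1-\theta\le4\eta$, then $\p_Y\rho_+\ge2\eta$ shows that the second zone contributes at most $C\eta^{1/8-1/2}$. For the third zone we fix $s$ and integrate in $Y$ first. Its contribution is at most
\[
\frac1\pi\int_0^\pi\frac{ds}{2\eta\cos^2\frac s2+(2\eta)^{-1/2}\sin^2\frac s2}=(2\eta)^{-1/4}.
\]
In all cases the last two zones contribute at most $C\eta^{1/8}(1-\theta)^{-1/2}$.
\end{proof}

\subsection{Prescribing the final profile}
At $\tau=0$ the solution above is close to $\cos s$. We now rearrange it in $s$ so that it equals, exactly, the initial profile of the next stage.

Let $\eta=\eta_q$. A \emph{target} consists of a profile $\widetilde\Theta\colon\widetilde I\to\R$, an interval $\widetilde I^\circ\subset\widetilde I$ and a number $\ell\in[1,2\pi]$, of one of the following two kinds.
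\begin{itemize}
\item \emph{Regular target:} the objects of Lemma \ref{lem:toda} for $\eta_{q+1}$, with $\ell=2\pi(1-C\eta^{1/8})$ and $C$ large.
\item \emph{Linear target:} $\widetilde\Theta(Y)=Y-\frac12$, $\widetilde I=[0,1]$, $\widetilde I^\circ=[\frac14,\frac34]$ and $\ell=1$.
\end{itemize}
In both cases $|\widetilde\Theta|\le1-\eta/4$. By (T4), the density $\widetilde\varrho=(\widetilde\Theta^{-1})'$ satisfies
\begin{equation}\label{dom}
\ell\,\widetilde\varrho(\theta)\sqrt{1-\theta^2}\le2-\eta .
\end{equation}

\begin{lemma}\label{lem:block}
Fix a target and let $T_0=(\log\lambda_q)^2$. There are smooth functions $\vartheta,\psi$ of $(\tau,Y,S)\in(-\infty,\eta]\times I\times\mathbb S$, with all derivatives bounded by $K$, which have the following properties. We write $\bar\vartheta$ for the mean of $\vartheta$ in $S$.
\begin{enumerate}
\item[(B1)] $\vartheta$ is transported by $(\dot Y,\dot S)=(\p_S\psi,-\p_Y\psi)$. If $\phi_\tau$ is the flow of this field from $\tau=-\infty$, then $\phi_\tau-{\rm id}$ and its derivatives are bounded by $K$.
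\item[(B2)] $\p_S\psi+\vartheta-\bar\vartheta$ and its derivatives are bounded by $K\lambda_q^{-1}$, and $\int_I(\bar\vartheta-\Theta)\,dY=0$.
\item[(B3)] $\vartheta=\Theta$ and $\psi=0$ for $\tau\le-T_0-1$, and also for $Y$ outside a compact subset of the interior of $I^\circ$.
\item[(B4)] There are disjoint intervals $J\subset I^\circ$ of equal length at least $\eta^3/4$ and of total length at least $1-C\eta^{1/4}$, and constants $B_J\in\R$, $A_J\in[1-\eta^{1/2},1]$, such that
\[
\vartheta(0,Y,S)=B_J+A_J\widetilde\Theta(S/\ell)\qquad\text{for }Y\in J,\ S\in\ell\,\widetilde I^\circ .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1: A weight at $\tau=0$.} Divide $[\eta^{1/4},1-\eta^{1/4}]$ into equal intervals $J'$ of length between $\eta^3/2$ and $\eta^3$. Let $J$ be the concentric part of $J'$ of relative length $1-\eta$. Define $A_J,B_J$ by
\[
[B_J-A_J,\ B_J+A_J]=[\max\nolimits_{J'}\rho_-,\ \min\nolimits_{J'}\rho_+],
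\]
where $\rho_\pm=b\pm R$ at $\tau=0$. For $Y\in J'$ and $s\in(\pi,2\pi)$ write $\theta=b+R\cos s$ and $\hat\theta=(\theta-B_J)/A_J$. For $\hat\theta\in\widetilde\Theta(\widetilde I)$ put
\[
\chi_0=\frac{\ell}{A_J}\,\widetilde\varrho(\hat\theta)\sqrt{(\rho_+-\theta)(\theta-\rho_-)}-1 .
\]
The functions $\rho_\pm$ vary by at most $C\eta^{5/2}$ on $J'$, and $|\hat\theta|\le1-\eta/4$. So the square root is at most $(1+C\eta^{3/2})A_J\sqrt{1-\hat\theta^2}$, and \eqref{dom} gives $|\chi_0|\le1-\eta^{C}$.

Multiply $\chi_0$ by a cutoff which is supported in this region and equals $1$ for $Y\in J$, $\hat\theta\in\widetilde\Theta(\widetilde I^\circ)$. Extend the product by zero and then as an odd function of $s$. Call the result $\chi(0,Y,s)$.

\textbf{Step 2: Rearrangement.} By (T3) and Gronwall's inequality, the flow of \eqref{todafield} has derivatives bounded by $K$, and it converges at the rate $Ke^{\eta\tau}$ as $\tau\to-\infty$. Transport $\chi$ by this flow. The flow commutes with $s\mapsto-s$, so $\chi$ stays odd. Define
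\[
\Sigma_\tau(Y,s)=\Big(Y,\ s+\int_0^s\chi(\tau,Y,s')\,ds'+c(\tau,Y)\Big),\qquad
\vartheta=(b+R\cos s)\circ\Sigma_\tau^{-1},
\]
where $c$ is chosen below. The map $\Sigma_\tau$ is a diffeomorphism of $I\times\mathbb S$ which sends $(1+\chi)\,dY\,ds$ to $dY\,dS$. The former measure is carried by the flow of \eqref{todafield}. Conjugating that flow by $\Sigma_\tau$ therefore gives an area-preserving flow which transports $\vartheta$.

Since $\chi$ is odd and $\cos$ is even, $\bar\vartheta=b$. The new flow thus has $\dot Y=-(\vartheta-\bar\vartheta)$. Adding $c$ changes the $S$-mean of $\dot S$ by $\p_\tau c$, and we choose $\p_\tau c$ so that this mean vanishes. The new velocity is then $(\p_S\psi,-\p_Y\psi)$ with $\psi=-\p_S^{-1}(\vartheta-\bar\vartheta)$.

At $\tau=0$, where the cutoff equals $1$, we have $dS/d\theta=\ell\,\widetilde\varrho(\hat\theta)/A_J$. Hence (B4) holds for a suitable choice of $c(0,\cdot)$. The identity $\int(b-\Theta)\,dY=0$ follows from \eqref{toda}. All derivatives of $\vartheta-\Theta$ and $\psi$ are bounded by $Ke^{\eta\tau}$.

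\textbf{Step 3: Starting at a finite time.} Let $\zeta$ be a non-increasing cutoff equal to $1$ near $-T_0-1$ and to $0$ on $[-T_0,\infty)$. Put $\beta(\tau)=\tau-\zeta(\tau)/(\tau+T_0+1)$. For $\tau>-T_0-1$ replace $(\vartheta,\psi)(\tau)$ by $(\vartheta(\beta(\tau)),\beta'(\tau)\psi(\beta(\tau)))$, and for $\tau\le-T_0-1$ use $(\Theta,0)$.

The derivatives of $\beta$ grow only polynomially in $|\beta|$, so the new functions are smooth. Properties (B1), (B3) and (B4) hold exactly. The error in (B2) is at most $Ke^{-\eta T_0/2}\le K\lambda_q^{-1}$.
\end{proof}

\section{The planar cascade}\label{sec:planar}

\subsection{The inductive hypothesis and the averaged equation}
At the beginning of stage $q$ we have a smooth function $\theta_q$ on $\T^2$, a profile $\Theta$ with its interval $I^\circ$, and a family of disjoint rectangles, called \emph{cells},
\[
Q=(x_Q+[0,l_q])\times(y_Q+r_qI^\circ),\qquad 1\le r_q\lambda_q\le2\pi,\qquad l_q\ge(K\lambda_{q-1})^{-1}.
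\]
We write $r=r_q$ and $Y=(y-y_Q)/r$. We assume that
\begin{enumerate}
\item[(H1)] $\theta_q=B_Q+A_Q\Theta(Y)$ on each cell, with $A_Q\in[\frac12,1]$;
\item[(H2)] $|\p_x^i\p_y^l\theta_q|\le K\lambda_{q-1}^i\lambda_q^l$ for all $i,l$;
\item[(H3)] $\p_y\p_x^2\Delta^{-1}\theta_q=\OO(\lambda_{q-2})$.
\end{enumerate}
For $q=q_0$ we take a single cell with $A_Q=1$, $l_q=\frac12$, $r_q=\lambda_q^{-1}$ and the profile of Lemma \ref{lem:toda}. We let $\theta_{q_0}$ be any smooth function satisfying (H1).

Let $\tnu(t)=\OO(N^{-2})$ with $0\le\tnu\le N^{-2}$. Given a planar velocity $u$, set
\[
D=\p_t+u\cdot\nabla,\qquad L=D-\tnu\Delta .
\]

\begin{definition}\label{def:flow}
A \emph{planar flow} in stage $q$ consists of smooth functions $u,\tid,\bar\theta$ of $(t,\varphi,\bx)$ and a smooth function $G(t,\varphi)=\OO(1)$ with $\int_\T G\,d\varphi=0$, such that:
\begin{enumerate}
\item[(P1)] $\diver u=0$, $\ u^{(x)}=\OO(N^{-1})$ and $u^{(y)}=-rG(\tid-\bar\theta)+\OO(r\delta)$;
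\item[(P2)] $L\tid=\OO(\delta)$;
\item[(P3)] $\tid=\bar\theta+\p_x^2H+\OO(\delta)$ with $H=\OO(N^{-2})$, and $\bar\theta=\theta_q+\p_y\beta$ with $\p_x^i\beta=\OO(\lambda_{q-1}^i/\lambda_q)$ for $i\le2$.
\end{enumerate}
\end{definition}

Condition (P1) is the thin-finger form of Darcy's law. The next lemma shows that such a flow solves the momentum equation with a buoyancy term and one additional quadratic term, up to an error with small curl. Section \ref{sec:lift} produces both terms.

\begin{lemma}\label{lem:avg}
Consider a planar flow and let $\theta=\tid+\OO(\delta)$ and $\Pi=\p_y^2\Delta^{-1}\theta$. Then
\begin{equation}\label{Pix}
\p_x\Pi=\OO(\lambda_{q-1}),
\end{equation}
and the field
\[
\mathcal R=Lu+r\,\p_tG\,\theta\,e_y-r^2G^2\,\Pi\nabla\theta
\]
satisfies $\curl\mathcal R=\OO(a^{-0.9})$. The proof of \eqref{Pix} does not use (H3).
\end{lemma}

\begin{proof}
By (H2) and (P3), $\p_x\bar\theta=\OO(\lambda_{q-1})$. Write $\theta=\bar\theta+\p_x^2H+f$ with $f=\OO(\delta)$. Then
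\[
\p_x\Pi=\p_y^2\Delta^{-1}(\p_x\bar\theta)+\p_x^2\Delta^{-1}(\p_x\p_y^2H)+\p_x\p_y\Delta^{-1}(\p_yf)
=\OO(\lambda_{q-1}+\lambda_q^2/N+\lambda_q\delta),
\]
which gives \eqref{Pix}. Similarly,
\[
\p_y\Pi-\p_y\bar\theta=-\p_y\p_x^2\Delta^{-1}\theta_q-\p_y^2\Delta^{-1}(\p_x^2\beta)+\p_x^2\Delta^{-1}(\p_y^3H)+\p_y^2\Delta^{-1}(\p_yf).
\]
The four terms are $\OO(\lambda_{q-2})$, $\OO(\lambda_{q-1}^2/\lambda_q)$, $\OO(\lambda_q^3/N^2)$ and $\OO(\lambda_q\delta)$. Since $a_q$ is increasing, all of them are $\OO(\lambda_{q-2})$. Therefore
\begin{equation}\label{c1}
r^2\curl(\Pi\nabla\theta)=-r^2\,\p_x\tid\,\p_y\bar\theta+\OO\Big(\frac1{a_{q-1}}+\frac{a_q}{a_{q-1}a_{q-2}}\Big).
\end{equation}

Next, (P1) gives $\curl u=-rG\,\p_x\tid+\OO(a_{q-1}^{-1})$. Using $\p_xu^{(x)}=-\p_yu^{(y)}$, (P1) and (P2),
\[
L\p_x\tid=\p_xL\tid+\p_yu^{(y)}\,\p_x\tid-\p_xu^{(y)}\,\p_y\tid=rG\,\p_x\tid\,\p_y\bar\theta+\OO(\lambda_{q-1}).
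\]
Since $\curl Lu=L\curl u$ and $L$ preserves the classes $\OO$,
\begin{equation}\label{c2}
\curl Lu=-r\,\p_tG\,\p_x\tid-r^2G^2\,\p_x\tid\,\p_y\bar\theta+\OO(a_{q-1}^{-1}).
\end{equation}
The main terms of \eqref{c1} and \eqref{c2} cancel in $\curl\mathcal R$, and the errors are $\OO(a^{-0.9})$.
\end{proof}

\subsection{A regular stage}\label{sec:reg}
Here $\Theta$ is the profile of Lemma \ref{lem:toda} for $\eta_q$, the time interval is $[t_q,t_{q+1}]$, and $\tnu\le a^{-2}N^{-2}$. Fix a target and take $\vartheta,\psi$ from Lemma \ref{lem:block}. Let $T=2(T_0+1)$.

\emph{A one-parameter family of flows.} For each cell choose $T_Q(x)\in[0,2T]$ which vanishes on the concentric part of $x_Q+[0,l_q]$ of relative length $1-\eta$, equals $2T$ near the endpoints, and satisfies $|\p_x^iT_Q|\le K\lambda_{q-1}^i$. For $\varsigma\in[-T,\eta]$ evaluate the block at
\[
\tau=A_Q(\varsigma-T_Q(x)),\qquad Y=(y-y_Q)/r,\qquad S=Nx,
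\]
and define on $Q$
\[
\tid=B_Q+A_Q\vartheta,\qquad \bar\theta=B_Q+A_Q\bar\vartheta,\qquad V=(-\p_y,\p_x)\big(rN^{-1}A_Q\psi\big).
\]
Outside the cells set $\tid=\bar\theta=\theta_q$ and $V=0$. By (B3) these functions are smooth, and they equal $\theta_q$, $\theta_q$ and $0$ everywhere when $\varsigma=-T$.

An $x$-derivative that falls on $T_Q$ is smaller by a factor $\OO(\delta)$ than one that falls on $S$. Hence (B1) and (B2) give
\begin{equation}\label{Vprop}
(\p_\varsigma+V\cdot\nabla)\tid=\OO(\delta),\qquad V^{(x)}=\OO(N^{-1}),\qquad V^{(y)}=-r(\tid-\bar\theta)+\OO(r\delta).
\end{equation}
Also (P3) holds, with $H=A_QN^{-2}\p_S^{-2}(\vartheta-\bar\vartheta)$ and $\beta=A_Qr\int^Y(\bar\vartheta-\Theta)$. By (B2) and (B3), $\beta$ is supported in the cells.

Let $\Phi_\varsigma$ be the flow of $V$ from $\varsigma=-T$. We claim that
\begin{equation}\label{Phi}
\Phi_\varsigma-{\rm id}=\big(\OO(N^{-1}),\ \OO(\lambda_q^{-1})\big).
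\end{equation}
In the variables $p=(Y,S)\in I\times\R$ write $\Phi_\varsigma(p)=\phi_{A_Q(\varsigma-T_Q(p))}(\hat p_\varsigma)$, with $T_Q$ frozen at the starting point $p$. By (B1), $\hat p_\varsigma$ solves an ordinary differential equation whose right-hand side is bounded, together with its derivatives in $(\varsigma,p,\hat p)$, by $K\delta(1+|\hat p-p|)$. The $\varsigma$-interval has length at most $K$. Thus $\hat p_\varsigma-p$ and its derivatives are at most $K\delta$, and \eqref{Phi} follows. The constants here involve only the block, and not $\theta_q$.

Set $\theta^0_\varsigma=\theta_q\circ\Phi_\varsigma^{-1}$. Integrating the first relation in \eqref{Vprop} along the flow gives
\begin{equation}\label{th0}
\theta^0_\varsigma=\tid+\OO(\delta).
\end{equation}

\emph{Dependence on $(t,\varphi)$.} We must pass from $\varsigma=-T$ to $\varsigma=0$ for every $\varphi$, with a speed $G$ of zero mean. Choose a cutoff $0\le\zeta_1\le1$ on $\T$ with $\int(1-\zeta_1)=\eta/(2T)$. Choose $\zeta_2\ge0$ with $\int\zeta_2=1$, supported where $\zeta_1=0$. Both can be taken $\OO(1)$. The function
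\[
\varsigma_1=-T+T\zeta_1\Big/\!\int\zeta_1
\]
has zero mean and takes values in $[-T,\eta]$.

On each half of $[t_q,t_{q+1}]$ let $f(t)=\OO(1)$ increase from $0$ to $1$ and be constant near the endpoints. Define
\[
\begin{aligned}
\varsigma&=-T+f(t)(\varsigma_1+T),& G&=\p_t\varsigma-\zeta_2\textstyle\int_\T\p_t\varsigma\,d\varphi &&\text{on the first half},\\
\varsigma&=(1-f(t))\,\varsigma_1,& G&=\p_t\varsigma &&\text{on the second half}.
\end{aligned}
\]
Then $G$ has zero mean and vanishes near $t_q$ and $t_{q+1}$. It differs from $\p_t\varsigma$ only where $\varsigma=-T$, and there $V=0$ and $\tid=\bar\theta$.

We evaluate all the functions above at $\varsigma(t,\varphi)$ and put $u=GV=\p_t\varsigma\,V$. By \eqref{Vprop} and $\tnu N^2\le\delta$, this is a planar flow. The function $\theta^0=\theta^0_{\varsigma(t,\varphi)}$ solves $D\theta^0=0$. It equals $\theta_q$ near $t_q$, and near $t_{q+1}$ it equals
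\[
\theta_{q+1}:=\theta^0_{\varsigma=0},
\]
which does not depend on $\varphi$.

\emph{The next cells.} By \eqref{Phi}, trajectories move by at most $K/N\ll\eta\,l_q$ in $x$. Those which end in the concentric part of $Q$ of relative length $1-2\eta$ therefore stay where $T_Q=0$. Along them $\theta^0=\tid$ exactly. By (B4), this part of $Q$ contains, for every $J$ and every full period in $S$, a rectangle on which
\[
\theta_{q+1}=B_Q+A_QB_J+A_QA_J\,\widetilde\Theta\big((x-x')/r_{q+1}\big),\qquad r_{q+1}=\ell/N,
\]
for some $x'$. These rectangles are the cells of stage $q+1$. Their length is $l_{q+1}=r|J|$, and the roles of $x$ and $y$ are exchanged.

Since $\sum_{q\ge q_0}\eta_q^{1/2}$ is small, (H1) holds at stage $q+1$. Property (H2) follows from \eqref{Phi}, because each stage multiplies the constants by a factor $K$ that depends only on its block. Property (H3) is \eqref{Pix} applied to \eqref{th0} at the final time.

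For the regular target the new cells fill a fraction $1-O(q^{-2})$ of the old ones. For the linear target they fill at least $1/20$. Thus, if the linear target is used at most once,
\begin{equation}\label{area}
\text{the total area of the cells is at least a constant }c_0>0\text{ independent of }q.
\end{equation}

\subsection{The last stage}\label{sec:last}
Here the preceding stage has used the linear target, so that $\theta_q=B_Q+A_Q(Y-\frac12)$ on each cell and $r=\lambda_q^{-1}$. The time interval is $[t_q,2]$, and $\tnu=N^{-2}$.

Let $t'=t_q+\frac1{4q}$ and $t''=t_q+\frac1{2q}$. Choose $G_1(t)=\OO(1)$ which vanishes near $t_q$ and satisfies
\[
G_1\ge4\ \text{ on }[t',2],\qquad G_1=4\ \text{ on }[1,2],\qquad \int_{t''}^2G_1\ge4\log\lambda_q .
\]
For $t\ge t'$ set
\[
m_Q(t)=\exp\Big(-\int_t^2(A_QG_1-1)\Big)\ \le\ m(t):=\exp\Big(-\frac14\int_t^2G_1\Big).
\]
Note that $\int_{t'}^2G_1m\le4$, and that $m_Q\ge e^{-3}$ on $[1,2]$.

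Fix a cutoff $\zeta_0\in C_c^\infty((\frac14,\frac34))$ equal to $1$ on $[0.4,0.6]$, and a small absolute constant $\epsilon_0>0$. For $\sigma\in[0,1]$ solve
\begin{equation}\label{vtoda}
\p_tb=G_1R\,\p_YR,\qquad \p_tR=G_1R\,\p_Yb+(A_QG_1-1)R,\qquad
(b,R)(t')=(0,\ \epsilon_0\sigma\zeta_0\,m_Q(t')).
\end{equation}
This system is symmetric hyperbolic. For $i\ge2$, the norm $E_i=\|(b,R)\|_{H^i}$ satisfies
\[
\dot E_i\le(A_QG_1-1)E_i+C_iG_1E_2E_i .
\]
Since $\int G_1m_Q\le4$, a continuity argument gives a solution on $[t',2]$ with $E_i\le C_i\epsilon_0m_Q$. The same estimate, applied to the differentiated system, bounds the $\sigma$-derivatives. Integrating the equation for $R$ gives
\begin{equation}\label{Rlow}
\tfrac12\epsilon_0\sigma\zeta_0\,m_Q\le R\le2\epsilon_0 .
\end{equation}
Both $b$ and $R$ are supported in $\supp\zeta_0$, and $\int b\,dY=0$.

We multiply $(b,R)$ by a cutoff in time which rises from $0$ to $1$ in $[t',t'']$, and extend by zero to $[t_q,t']$. On $[t',t'']$ we have $m\le\lambda_q^{-1}$, so this creates errors of size $K\lambda_q^{-1}\le K\delta$ in \eqref{vtoda}.

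Now take $\sigma=\zeta_Q(x)\zeta_1(\varphi)$. Here $\zeta_Q$ is a cutoff at scale $l_q$, compactly supported in $(x_Q,x_Q+l_q)$ and equal to $1$ on the middle half. The fixed cutoff $\zeta_1$ equals $1$ on half of $\T$, and vanishes on the support of a fixed $\zeta_2$ with $\int\zeta_2=1$. Define
\begin{gather*}
G=G_1(1-\zeta_2),\qquad \bar\theta=\theta_q+b,\qquad \tid=\bar\theta+R\cos(Nx),\\
u=(-\p_y,\p_x)\big(-rN^{-1}G_1R\sin(Nx)\big),
\end{gather*}
with $b=R=0$ outside the cells.

We have $G=G_1$ wherever $R\ne0$. If $\sigma$ were constant and the time cutoff absent, \eqref{vtoda} would say exactly that $D\tid=N^{-2}\p_x^2\tid$ on the cells. The remaining terms, including $N^{-2}\p_y^2\tid$, are $\OO(\delta)$. So this is a planar flow. In the variables $(Nx,\lambda_qy)$, the Lipschitz norm of $u$ vanishes for $t\le t'$ and is at most $CG_1m+K\delta$ afterwards. Hence
\begin{equation}\label{lip}
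\text{the time integral of this Lipschitz norm is bounded independently of }q .
\end{equation}

\subsection{Estimates for the advection--diffusion equation}

\begin{lemma}\label{lem:lin}
In a regular stage or in the last stage, let $Lf=f_1$ and $f(t_q)=f_0$. If $f_0=\OO(A)$ and $f_1=\OO(A)$, then $f=\OO(A)$. If $f_0=\OO(A)$ and $f_1=\Ow(A)$, then $f=\Ow(A)$.
\end{lemma}

\begin{proof}
It suffices to bound the derivatives in $(\bx,\varphi)$, since time derivatives can then be read from the equation.

In the last stage we differentiate the equation in the variables $(Nx,\lambda_qy,\varphi)$. We argue by induction on the total order and, for fixed total order, on the number of $\varphi$-derivatives. The only terms not controlled by the induction have as coefficients the first spatial derivatives of the rescaled velocity. We conclude by the maximum principle and \eqref{lip}.

In a regular stage we use the vector fields
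\[
X_1=(\Phi_\varsigma)_*(N^{-1}\p_x),\qquad X_2=(\Phi_\varsigma)_*(\lambda_q^{-1}\p_y),\qquad X_3=\p_\varphi+\p_\varphi\varsigma\,V\cdot\nabla ,
\]
which commute with $D$. By \eqref{Phi}, they and the fields $N^{-1}\p_x,\lambda_q^{-1}\p_y,\p_\varphi$ are combinations of each other with coefficients $\OO(1)$. For a multi-index $\iota$, the commutator $[X^\iota,\Delta]f$ is therefore a sum of terms $\OO(N)\nabla X^{\iota'}f$ and $\OO(N^2)X^{\iota'}f$ with $|\iota'|\le|\iota|$.

Let $\mathcal E=\sum_{|\iota|\le i}|X^\iota f|^2$. In $L\mathcal E$ the gradient terms are absorbed by $-2\tnu\sum|\nabla X^\iota f|^2$, so
\[
L\mathcal E\le(1+K\tnu N^2)\,\mathcal E+KA^2 .
\]
Since $K\tnu N^2\le Ka^{-2}\to0$, the maximum principle gives the claim.
\end{proof}

\section{From planar flows to solutions on \texorpdfstring{$\T^4$}{T4}}\label{sec:lift}

Fix a stage, a planar flow, and a function $\tf=\tid+\OO(\delta)$. Recall that $r=\OO(a/N)$ and $\omega=a^4$.

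\subsection{The vibrating change of variables}
Put $g=\sqrt2\,G$ and
\[
P_0=r\Delta^{-1}\p_x\tf,\qquad W=r\,\PP(\tf e_x)=r\tf e_x-\nabla P_0 .
\]
Both $W$ and $\nabla P_0$ are $\OO(a/N)$. Since $G$ has zero mean in $\varphi$, we can define $\Gamma(t,\varphi)\in\R^2$, of zero mean in $\varphi$, by
\begin{equation}\label{Gamma}
2\eps\,\p_\varphi\Gamma=rG\,e_y-r\,\p_t\big(\omega^{-1}g\cos\omega t\big)\,e_x .
\end{equation}
The notation $(\nabla W)^T\nabla P_0$ stands for the field with components $\sum_l\p_iW^{(l)}\p_lP_0$. Let $Z=Z_1\sin\omega t+Z_2\cos2\omega t$, where
\[
Z_1=2r\,\p_tg\,\tf e_x-2D(gW)+\tnu g\Delta W,\qquad Z_2=G^2(\nabla W)^T\nabla P_0-g^2\,W\cdot\nabla W .
\]
Both $Z_1$ and $Z_2$ are $\OO(a^2/N)$. Let $\Psi(t,\varphi,\cdot)$ be the time-one map, with $(t,\varphi)$ frozen, of the divergence-free field
\[
\xi=\omega^{-1}gW\cos\omega t+\omega^{-2}\big(\PP Z_1\sin\omega t+\tfrac14\PP Z_2\cos2\omega t\big)=\Ow(a^{-3}/N).
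\]
Then
\begin{equation}\label{Psi}
\Psi=\bx+\xi+\tfrac12\,\xi\cdot\nabla\xi+\Ow(a^{-9}/N)=\bx+\omega^{-1}gW\cos\omega t+\Ow(a^{-6}/N).
\end{equation}
We define the volume-preserving diffeomorphisms
\[
\Xi_t(\bx,z)=\big(\Psi(t,k\cdot z,\bx)+\Gamma(t,k\cdot z),\ z\big).
\]
They equal the identity on every time interval on which $G\equiv0$. By \eqref{dio},
\begin{equation}\label{kGamma}
|k|\,\Gamma=\Ow(a^{-20}).
\end{equation}

The Laplacian of $\T^4$, pulled back by $\Xi_t$, acts on functions of $(\bx,\varphi)$ as
\[
\Delta_\Xi f=\diver(\mathsf M\nabla f)+|k|^2(\p_\varphi-\mathsf b\cdot\nabla)^2f,\qquad
\mathsf M=(\nabla\Psi)^{-1}(\nabla\Psi)^{-T},\quad \mathsf b=(\nabla\Psi)^{-1}\p_\varphi(\Psi+\Gamma).
\]
Here $\diver\mathsf b=0$ and $|k|\mathsf b=\Ow(a^{-20})$. By \eqref{Psi}, $\mathsf M-{\rm Id}=\omega^{-1}\cos(\omega t)\,\mathsf M_1+\Ow(a^{-6})$, where $\mathsf M_1=\OO(a)$ is a multiple of $G$. Hence, for $f=\Ow(A)$,
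\begin{equation}\label{lap}
(\Delta_\Xi-\Delta)f=\diver\big(\omega^{-1}\cos(\omega t)\,\mathsf M_1\nabla f+\Ow(a^{-6}NA)\big)+|k|^2\p_\varphi^2f .
\end{equation}
In particular $(\Delta_\Xi-\Delta)f=\Ow(a^{-3}N^2A)$.

\subsection{The force}
Given a scalar $\theta$ and a planar field $w$, both functions of $(t,\varphi,\bx)$, let
\[
\DD=\p_t+(u+w)\cdot\nabla+\eps\theta\,\p_\varphi .
\]
On functions of $(t,\varphi,\bx)$ this is the material derivative of the field $(u+w,\theta e)$ on $\T^4$.

\begin{proposition}\label{prop:lift}
Assume that $\theta=\tf+\Ow(a^{-6})$ and $w=\Ow(a^{-8}/N)$. Assume also that, for some $\mathsf h(t,\varphi)=\Ow(\eps)$,
\begin{equation}\label{scalar}
\diver w+\eps\,\p_\varphi\theta=0,\qquad (\DD-\tnu\Delta_\Xi)\theta=\mathsf h+\Ow(N^{-3}).
\end{equation}
Define $v$ by $v\circ\Xi=(\DD(\Psi+\Gamma),\ \theta e)$. Then $v$ is smooth and divergence free, and
\[
\p_tv+v\cdot\nabla v+\nabla_{\bx,z}\,p=\tnu\Delta v+F,\qquad \|F(t)\|_{C^{1,\alpha}(\T^4)}\le Ka^{-0.3},
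\]
for a smooth pressure $p$. Moreover $\|v\|_{C^i}\le KN^i$ in space. The $\bx$-component of $v$ has size at most $Ka^{-1}$ and gradient at most $Ka$, and the $z$-gradient of $v$ is at most $Ka^{-20}N$.
\end{proposition}

\begin{proof}
By \eqref{scalar}, the field $(u+w,\theta e)$ is divergence free. The field $v$ is the velocity of its flow composed with $\Xi_t$, so $v$ is divergence free too. In the same way,
\[
(\p_tv+v\cdot\nabla v-\tnu\Delta v)\circ\Xi=\big((\DD-\tnu\Delta_\Xi)\DD(\Psi+\Gamma),\ (\DD-\tnu\Delta_\Xi)\theta\,e\big).
\]
The second component is given by \eqref{scalar}. We now expand the first.

\textbf{Step 1: The shear acts as gravity.} We have $\DD\Gamma=\p_t\Gamma+\eps\theta\,\p_\varphi\Gamma$, and $\eps\Gamma=\Ow(a/N)$. Using \eqref{dio}, \eqref{scalar} and $\theta-\tf=\Ow(a^{-6})$, we find
\[
(\DD-\tnu\Delta_\Xi)\DD\Gamma=E+2\eps\,\tf\,\p_t\p_\varphi\Gamma+\Ow(a^{-1}/N),\qquad
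E=\p_t^2\Gamma-\tnu|k|^2\p_t\p_\varphi^2\Gamma .
\]
The term $E$ does not depend on $\bx$. By \eqref{Gamma},
\[
2\eps\,\p_t\p_\varphi\Gamma=r\,\p_tG\,e_y+r\big(\omega g\cos\omega t+2\,\p_tg\sin\omega t\big)e_x+\Ow(a^{-3}/N).
\]

\textbf{Step 2: The vibration.} The operator $\DD-D$ gains a factor $a^{-8}$ on the classes $\Ow$, and $(\DD-D)\bx=w$. So \eqref{Psi} gives
\begin{align*}
\DD\Psi&=u-gW\sin\omega t+\Ow(a^{-2}/N),\\
\DD^2\Psi&=Du-\omega gW\cos\omega t-2D(gW)\sin\omega t-g^2\,W\cdot\nabla W\cos2\omega t-\PP Z+\Ow(a^{-1}/N).
\end{align*}
By \eqref{lap} and $\tnu\le N^{-2}$,
\[
\tnu\Delta_\Xi\DD\Psi=\tnu\Delta u-\tnu g\Delta W\sin\omega t+\Ow(a^{-2}/N).
\]
Let $\mathcal F=(\DD-\tnu\Delta_\Xi)\DD(\Psi+\Gamma)-E$. Adding the expansions, we obtain
\begin{align*}
\mathcal F={}&Lu+r\,\p_tG\,\tf e_y+\omega g\cos\omega t\,\nabla P_0+(Z-\PP Z)\\
&-G^2\cos2\omega t\,(\nabla W)^T\nabla P_0+\Ow(a^{-1}/N).
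\end{align*}
In particular $\mathcal F=\Ow(a^5/N)$.

\textbf{Step 3: The curl.} Since $\Psi$ preserves area,
\[
\curl(\mathcal F\circ\Psi^{-1})\circ\Psi=\curl\big((\nabla\Psi)^T\mathcal F\big).
\]
By \eqref{Psi}, multiplication by $(\nabla\Psi)^T$ changes $\mathcal F$, up to $\Ow(a^{-1}/N)$, only by the term
\[
g^2\cos^2\omega t\,(\nabla W)^T\nabla P_0=G^2(1+\cos2\omega t)(\nabla W)^T\nabla P_0 .
\]
With $\Pi=\p_y^2\Delta^{-1}\tf$ we have $\p_xP_0=r(\tf-\langle\tf\rangle-\Pi)$. Hence
\[
(\nabla W)^T\nabla P_0=r\,\p_xP_0\,\nabla\tf-\tfrac12\nabla|\nabla P_0|^2=-r^2\,\Pi\nabla\tf+\text{a gradient}.
\]
Therefore $(\nabla\Psi)^T\mathcal F=\mathcal R+\text{a gradient}+\Ow(a^{-1}/N)$, where $\mathcal R$ is the field of Lemma \ref{lem:avg} for $\tf$. That lemma gives $\curl(\mathcal F\circ\Psi^{-1})=\Ow(a^{-0.9})$.

\textbf{Step 4: Conclusion.} Decompose $\mathcal F\circ\Psi^{-1}=f+\nabla P$ with $\diver f=0$ and $\langle P\rangle=0$. Then
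\[
f,\ P,\ \nabla P=\Ow(a^5/N),\qquad \nabla f=\Ow(a^{-0.9}).
\]
We evaluate these functions at $\bx-\Gamma$, and we set $p=-P$ and
\[
F=\Big(E+f,\ \ \big[(\DD-\tnu\Delta_\Xi)\theta\big]\circ\Xi^{-1}\,e-\nabla_zP\Big).
\]
After the translation by $\Gamma$, the operator $\nabla_z$ acts as $k(\p_\varphi-\p_\varphi\Gamma\cdot\nabla)$. By \eqref{dio} and \eqref{kGamma} it costs at most a factor $Ka^{-20}N$, and it costs only $K|k|$ on functions independent of $\bx$. Consequently:
\begin{itemize}
\item $E$ has $C^1$ norm at most $K\omega^2a^{-20}$, and $\mathsf h$ has $C^1$ norm at most $K\eps|k|$;
\item $f$ has $C^1$ norm at most $Ka^{-0.9}$;
\item $\nabla_zP=k\,\p_\varphi P-k\,\p_\varphi\Gamma\cdot\nabla P$ has $C^1$ norm at most $Ka^{-5}$.
\end{itemize}
One more derivative costs at most $KN$. Thus $\|F\|_{C^1}\le Ka^{-0.9}$ and $\|F\|_{C^2}\le Ka^{-0.9}N$. Since $N^\alpha=a^{0.501}$, interpolation gives the bound on $F$.

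The bounds on $v$ follow in the same way from $\theta=\Ow(1)$, $\DD(\Psi+\Gamma)=\p_t\Gamma+\Ow(a/N)$ and \eqref{kGamma}.
\end{proof}

\section{Proof of Theorem \ref{thmA}}\label{sec:proof}

\subsection{Strategy of the proof}
We first construct $v_0$ on $[0,1)$ from infinitely many regular stages without viscosity. For each $\nu_j$ we follow $v_0$ as long as $\nu_j\Delta v_0$ is small in $C^{1,\alpha}$. We then perform a bounded number of further stages, with the viscosity included in the equation for $\theta$, and we finish with the last stage.

\subsection{The inviscid solution}
On $[0,t_{q_0}]$ let $v_0=(0,\zeta(t)\theta_{q_0}e)$, where $\zeta$ is smooth, vanishes near $0$ and equals $1$ near $t_{q_0}$. The force is $(0,\zeta'\theta_{q_0}e)$ and the pressure is zero.

On each $[t_q,t_{q+1}]$ with $q\ge q_0$ we use a regular stage with the regular target and $\tnu=0$. We take
\[
\theta=\tf=\theta^0,\qquad w=\eps\,\theta^0\,\p_\varphi\varsigma\,V=\OO(\eps a/N).
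\]
Since $(\p_\varsigma+V\cdot\nabla)\theta^0_\varsigma=0$ and $\diver V=0$,
\[
\diver w=-\eps\,\p_\varphi\theta^0,\qquad
\DD\theta^0=(\p_t\varsigma+\eps\theta^0\p_\varphi\varsigma)(\p_\varsigma+V\cdot\nabla)\theta^0_\varsigma=0 .
\]
So Proposition \ref{prop:lift} applies, thanks to \eqref{th0} and \eqref{dio}. Near each $t_q$ the resulting velocity is $(0,\theta_qe)$, with zero force and zero pressure.

We obtain a smooth solution $v_0$ of the forced Euler equations on $[0,1)$. Its force satisfies $\|F_0(t)\|_{C^{1,\alpha}}\le Ka_q^{-0.3}$ in stage $q$. Setting $F_0=0$ for $t\ge1$ thus gives $F_0\in C([0,2];C^{1,\alpha})$. By (H1) and (T1), $\|\nabla v_0(t_q)\|_\infty\ge\eta_q/r_q\to\infty$.

\subsection{The viscous solutions}
Fix $j$ large. Let $q_1$ be the first stage with $j(q_1)=j$, and set
\[
q_*=q_1+220,\qquad \Lambda=\lambda_{q_*+1},\qquad \nu=\nu_j=\Lambda^{-2}.
\]
Since $1.55<1.002^{221}<1.56$ and $\eps_j^{-1}>\lambda_{q_1}^{0.94/1.002}$,
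\begin{equation}\label{blockpar}
\Lambda^{0.64}\le\lambda_{q_1}\le\lambda_{q_1+1}\le\Lambda^{0.65},\qquad \eps_j\le\Lambda^{-0.6}.
\end{equation}
All the stages $q_1\le q\le q_*$ use the same $k=k_j$ and $\eps=\eps_j$. For $q_1\le q<q_*$ we take regular stages, with the linear target in stage $q_*-1$ and the regular target otherwise. Stage $q_*$ is the last stage, on $[t_{q_*},2]$.

Let $\tnu(t)$ vanish near $t_{q_1}$, increase smoothly to $\nu$ during stage $q_1$, and equal $\nu$ afterwards. In the regular stages $\tnu N^2\le a^{-2}$, as required.

In what follows, bounds are understood stage by stage. By Lemma \ref{lem:lin}, a bound $A_q$ on a source gives the same bound on the solution whenever $A_q$ is non-decreasing in $q$.

\medskip
\textbf{Step 1: The planar scalar.} Let $\tf$ solve $L\tf=0$ on $[t_{q_1},2]$ with $\tf(t_{q_1})=\theta_{q_1}$. In the regular stages $L(\tf-\theta^0)=\tnu\Delta\theta^0$, so
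\[
\tf-\theta^0=\OO(\nu\lambda_{q+1}^2)=\OO(\delta_q).
\]
In particular $\tf(t_{q_*})-\theta_{q_*}=\OO(a_{q_*}^{-2})$. Using \eqref{th0} in the regular stages, and (P2) with Lemma \ref{lem:lin} in the last one, we obtain
\begin{equation}\label{flat}
\tf=\tid+\OO(\delta)\qquad\text{in all the stages }q_1\le q\le q_* .
\end{equation}
We define $\Xi$ from $\tf$ as in Section \ref{sec:lift}.

\medskip
\textbf{Step 2: Reformulation of \eqref{scalar}.} We look for $\theta$ with $\langle\theta\rangle=\langle\theta_{q_1}\rangle$, and take
\[
w=w[\theta]=-\eps\,\nabla\Delta^{-1}\p_\varphi\theta,\qquad \mathsf h=\eps\,\p_\varphi\langle\theta^2\rangle .
\]
The first condition in \eqref{scalar} then holds, and
\[
(\DD-\tnu\Delta_\Xi)\theta-\mathsf h=L\theta+\mathcal P(\theta),
\]
where
\[
\mathcal P(\theta)=\diver(w[\theta]\theta)+\eps\,\p_\varphi\big(\theta^2-\langle\theta^2\rangle\big)-\tnu(\Delta_\Xi-\Delta)\theta .
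\]
We introduce two classes of functions with zero mean in $\bx$:
\begin{itemize}
\item $f\in\mathcal B(A)$ if $f=\Ow(A)$ and $\nabla\Delta^{-1}f=\Ow(\Lambda^{-1/2}A)$;
\item $f\in\mathcal S(A)$ if $f=\diver\Ow(A/N)+\Ow(\Lambda^{-1/2}A)$.
\end{itemize}
Let $A_q$ be non-decreasing, and suppose that $Lf\in\mathcal S(A)$ and $f(t_{q_1})=0$. We claim that $f\in\mathcal B(A)$. Indeed, Lemma \ref{lem:lin} gives $f=\Ow(A)$. By \eqref{blockpar}, the quantities $u$, $\tnu N$ and $1/N$ are all $\OO(\Lambda^{-1/2})$. So we may integrate in time the identity
\[
\p_t\nabla\Delta^{-1}f=\nabla\Delta^{-1}\diver(\tnu\nabla f-uf)+\nabla\Delta^{-1}Lf .
\]
The same identity for $\tf$ shows that $\tf-\theta_{q_1}\in\mathcal B(1)$.

Set
\[
\gamma_q=\nu\lambda_{q+1}^2a_q^{-3}+\Lambda^{-0.1}.
\]
This is increasing in $q$, and $\gamma_q\le2a_q^{-3}\le2\Lambda^{-0.003}$. If $f\in\mathcal B(A)$, then \eqref{blockpar} gives
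\[
w[f]=\Ow(\Lambda^{-1.1}A)=\Ow(\Lambda^{-0.1}A/N).
\]
Also $\eps$ and $\tnu|k|^2$ are at most $\Lambda^{-0.1}\Lambda^{-1/2}$. Together with \eqref{lap}, this shows that for $\theta,\theta'\in\theta_{q_1}+\mathcal B(1)$,
\begin{equation}\label{contr}
\mathcal P(\theta)\in\mathcal S(\gamma),\qquad\text{and}\qquad
\theta-\theta'\in\mathcal B(A)\ \Longrightarrow\ \mathcal P(\theta)-\mathcal P(\theta')\in\mathcal S(\gamma A).
\end{equation}

\medskip
\textbf{Step 3: A finite iteration.} Let $\theta^{(0)}=\tf$, and solve
\[
L\theta^{(i+1)}=-\mathcal P(\theta^{(i)}),\qquad \theta^{(i+1)}(t_{q_1})=\theta_{q_1}.
\]
By \eqref{contr} and induction, $\theta^{(i+1)}-\theta^{(i)}\in\mathcal B(\gamma^{i+1})$. Take $\theta=\theta^{(1000)}$. Then
\[
L\theta+\mathcal P(\theta)=\mathcal P(\theta^{(1000)})-\mathcal P(\theta^{(999)})=\Ow(\Lambda^{-3}).
\]
So \eqref{scalar} holds, and $w=\Ow(\Lambda^{-1.1})=\Ow(a^{-8}/N)$.

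It remains to show that $\theta-\tf=\Ow(a^{-6})$. We already know that $\theta-\theta^{(1)}=\Ow(\gamma^2)=\Ow(a^{-6})$. For the first iterate we use the oscillation in time. By \eqref{lap},
\[
\mathcal P(\tf)=\omega^{-1}\cos(\omega t)\,\Upsilon+\Ow(\gamma'),\qquad
\Upsilon=-\tnu\diver(\mathsf M_1\nabla\tf)=\OO(\nu N^2a),
\]
where $\gamma'_q=\nu\lambda_{q+1}^2a_q^{-6}+\Lambda^{-0.1}$ is increasing in $q$ and at most $2a_q^{-6}$. Like $G$, the function $\Upsilon$ vanishes near each $t_q$. Hence
\[
L\big(\theta^{(1)}-\tf+\omega^{-2}\sin(\omega t)\,\Upsilon\big)=\omega^{-2}\sin(\omega t)\,L\Upsilon+\Ow(\gamma')=\Ow(\gamma').
\]
Lemma \ref{lem:lin} gives $\theta^{(1)}-\tf=\Ow(a^{-6})$, as required.

\medskip
\textbf{Step 4: Convergence of the forces.} Proposition \ref{prop:lift} now gives a smooth solution $v$ on $[t_{q_1},2]$, with viscosity $\tnu$ and a force $F$. Near $t_{q_1}$ we have $G=0$ and $\tnu=0$, so there $v=(0,\theta_{q_1}e)=v_0$. Define
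\[
(v_\nu,F_\nu)=
\begin{cases}
(v_0,\ F_0-\nu\Delta v_0)&\text{on }[0,t_{q_1}],\\
(v,\ F-(\nu-\tnu)\Delta v)&\text{on }[t_{q_1},2].
\end{cases}
\]
This is a smooth solution of \eqref{NS}. It is bounded uniformly in $j$, by the maximum principle for $\theta^0$ and $\tf$ and by Proposition \ref{prop:lift}.

The added viscous terms are present only for $t\le t_{q_1+1}$. By \eqref{blockpar} their $C^{1,\alpha}$ norm is at most
\[
K\nu\lambda_{q_1+1}^{3+\alpha}\le K\Lambda^{-0.04}.
\]
On $[t_{q_1},2]$, both $F$ and $F_0$ have $C^{1,\alpha}$ norm at most $a_{q_1}^{-0.2}$ for large $j$. Since $q_1\to\infty$ as $j\to\infty$, we obtain \eqref{conv}.

\medskip
\textbf{Step 5: The dissipation.} For $t\le t_{q_*}$ we have $\nu|\nabla v_\nu|^2\le K\nu\lambda_{q_*}^2\to0$. In the last stage $N=\Lambda$. By \eqref{flat} and Step 3,
\[
\nabla\theta=-NR\sin(Nx)\,e_x+o(N)
\]
uniformly, where $R$ is the amplitude from Subsection \ref{sec:last}. Moreover $\nabla\Psi\to{\rm Id}$ uniformly. By Proposition \ref{prop:lift}, the gradient of the $\bx$-component of $v$ and the $z$-gradient of $v$ are $o(N)$. Therefore
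\[
\big(\nu|\nabla v_\nu|^2\big)\circ\Xi=|e|^2R^2\sin^2(Nx)+o(1)
\]
uniformly on $[t_{q_*},2]\times\T^4$. The upper bound in \eqref{diss} follows from \eqref{Rlow}.

For $t\in[1,2]$, \eqref{Rlow} gives $R\ge\frac12e^{-3}\epsilon_0$ wherever $\zeta_0=\zeta_Q=\zeta_1=1$. In this bound $e^{-3}$ is the number $\exp(-3)$. The set in question contains a fixed fraction of every cell, for half of the values of $\varphi$. The cells have total area at least $c_0$ by \eqref{area}, and their length is much larger than $1/N$. Since $\Xi_t$ preserves volume, we obtain the lower bound in \eqref{diss} for all large $j$. We discard the finitely many other values of $j$.

\medskip
\textbf{Step 6: The weak limit.} In a regular stage $\p_t\theta^0=-\diver(u\theta^0)$ with $|u|\le K/\lambda_q$, so $\|\theta^0-\theta_q\|_{H^{-1}}\le K/\lambda_q$. Hence the functions $\theta_q$ of the inviscid construction converge weakly* to some $\theta_\infty\in L^\infty(\T^2)$. As $t\uparrow1$, the maps $\Xi_t$ tend uniformly to the identity and the $\bx$-component of $v_0$ tends uniformly to zero. So $v_0(t)\rightharpoonup(0,\theta_\infty e)$.

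This limit does not depend on $z$, so it is a stationary solution of the unforced Euler equations. We extend $v_0$ by it for $t\ge1$, and obtain a bounded weak solution on $[0,2]$ with force $F_0$.

We have $v_{\nu_j}=v_0$ on $[0,t_{q_1}]$. For $t\ge t_{q_1}$ we have $\theta-\theta_{q_1}\in\mathcal B(1)$, so $\|\theta-\theta_{q_1}\|_{H^{-1}}\le K\Lambda^{-1/2}$. Thus $v_{\nu_j}(t)\rightharpoonup(0,\theta_\infty e)$ for every $t\in[1,2]$. It follows that $v_{\nu_j}\to v_0$ weakly* in $L^\infty$, and the proof of Theorem \ref{thmA} is complete. \qed

\end{document}
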